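\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\D}{\mathcal{D}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[Sharp bounds on distances between boundary slopes]
{Sharp bounds on distances between boundary slopes\\ for hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{boundary slopes, exceptional Dehn fillings, hyperbolic volume}
\subjclass[2020]{Primary 57K32; Secondary 57K35, 20F65}

\begin{abstract}
The distance between the boundary slopes of two essential surfaces in a cusped hyperbolic $3$-manifold is at most $8$ times the product of their Euler characteristics per boundary component. If the volume is large, $8$ can be replaced by $2+\varepsilon$, even for singular surfaces. The constants $8$ and $2$ are best possible. Consequently, unless the manifold is a Dehn filling of a member of a fixed finite list, any two of its non-hyperbolic fillings with infinite fundamental group are at distance at most $2$.
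\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected orientable $3$-manifold whose interior is hyperbolic of finite volume, and let $T$ be one of its boundary tori. The \emph{distance} $\Delta(R_1,R_2)$ between two slopes on $T$ is their minimal intersection number. A slope $R$ is \emph{exceptional} if the Dehn filling $M(R)$ is not hyperbolic. Exceptional slopes are detected by surfaces of small genus, so estimates of distances between boundary slopes are basic to the study of Dehn surgery.

Ichihara and Mizushima \cite{IM} proved such an estimate for Montesinos knots, and asked for a sharp one for general manifolds \cite[Problem~2]{IM}. This paper determines (1) the best constant in their estimate over all cusped hyperbolic manifolds, and (2) its limiting value as the volume tends to infinity.

By an \emph{essential singular surface} we mean a map $f\colon(F,\partial F)\to(M,\partial M)$, with $F$ compact and connected and $\chi(F)<0$, which is injective on $\pi_1$ and sends no essential arc to an arc homotopic rel endpoints into $\partial M$. If $f$ is an embedding, we call $F$ an \emph{essential surface}. For two-sided surfaces this amounts to incompressibility and boundary-incompressibility. We say that $F$ has \emph{slope} $R$ if $f(\partial F)$ meets $T$ and every boundary component mapped to $T$ represents a multiple of $R$. The sum of the absolute values of these multiples is denoted by $b$. For an embedded surface, $b$ is the number of boundary components on $T$. The surface may be non-orientable, and it may have further boundary on the other tori.

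\subsection{Bound for all manifolds}

Our first theorem removes the restriction to Montesinos knots from \cite[Corollary~1.7]{IM} in the hyperbolic case.

\begin{theorem}\label{Thm:Eight}
For $i=1,2$, let $F_i$ be an essential surface in $M$ with slope $R_i$, Euler characteristic $\chi_i$, and $b_i$ boundary components on $T$. Then
\begin{equation}\label{Eq:Eight}
\Delta(R_1,R_2)\le 8\cdot\frac{-\chi_1}{b_1}\cdot\frac{-\chi_2}{b_2}.
\end{equation}
Equality occurs for the figure-eight knot exterior.
\end{theorem}

\begin{corollary}\label{Cor:Genus}
Suppose moreover that $F_i$ is orientable of genus $g_i\ge1$, with $\partial F_i\subset T$. Then $\Delta(R_1,R_2)\le8(2g_1-1)(2g_2-1)$. If $b_1,b_2\ge2$, then $\Delta(R_1,R_2)\le 8g_1g_2$.
\end{corollary}

The case $g_1=g_2=1$ is Gordon's bound $8$ for punctured tori \cite{G}, of which we obtain a short proof.

\subsection{Bound for manifolds of large volume}

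Our main result is that a much stronger inequality holds outside a class of manifolds of bounded volume.

\begin{theorem}\label{Thm:Two}
For every $\varepsilon>0$ there is a constant $V(\varepsilon)$ with the following property. If $\operatorname{vol}(M)>V(\varepsilon)$, then any two essential singular surfaces in $M$, with slopes $R_1$ and $R_2$ on $T$, satisfy
\begin{equation}\label{Eq:Two}
\Delta(R_1,R_2)\le(2+\varepsilon)\cdot\frac{-\chi_1}{b_1}\cdot\frac{-\chi_2}{b_2}.
\end{equation}
The number $2$ cannot be lowered, even for embedded surfaces.
\end{theorem}

The constant $V(\varepsilon)$ does not depend on the surfaces. Since singular surfaces are allowed, the theorem applies to small Seifert fibered fillings as well as to reducible and toroidal ones.

\begin{corollary}\label{Cor:Filling}
There is a constant $V$ such that, if $\operatorname{vol}(M)>V$, any two exceptional slopes on $T$ whose fillings have infinite fundamental group are at distance at most $2$. In particular, there are at most four such slopes. Distance $2$ occurs for manifolds of arbitrarily large volume.
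\end{corollary}

\begin{corollary}\label{Cor:List}
There is a finite list of hyperbolic $3$-manifolds such that every $M$ having two such slopes at distance at least $3$ is in the list or is a Dehn filling of a member of the list.
\end{corollary}

The closest earlier result is due to Agol \cite{A2}, who obtained the bound $5$ for exceptional slopes on manifolds of large volume. His bound also covers fillings with finite fundamental group, which our method does not. Our constant $V$ comes from a compactness argument and is not explicit.

Section~2 reviews the algebraic tools, and Section~3 collects facts about surfaces. Theorems~\ref{Thm:Eight} and~\ref{Thm:Two} are proved in Sections~4 and~5. Section~6 compares them with earlier work and lists some questions.

\section{The division ring of Linnell}

The proof of Theorem~\ref{Thm:Two} counts intersection points by means of dimensions over a division ring. Here we state the known results that it uses.

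\subsection*{Operator algebras}

For a countable group $\Gamma$, let $\N(\Gamma)$ be its von Neumann algebra, $\U(\Gamma)$ the algebra of affiliated operators, and $\D(\Gamma)$ the division closure of $\C\Gamma$ in $\U(\Gamma)$. For a subgroup $H$, the corresponding rings are subrings of those for $\Gamma$. A general reference is \cite[Chapters~8 and~10]{Lu}.

\begin{itemize}
\item[(D1)] If $\Gamma$ is locally indicable, then $\D(\Gamma)$ is a division ring \cite{JL}, and so is each $\D(H)$. If $H'$ is normal of finite index in $H$, then a set of coset representatives is a basis of $\D(H)$ over $\D(H')$.
\item[(D2)] For $u_1,\dots,u_k\in\U(H)$ there is an invertible $v\in\U(H)$ with all $vu_i\in\N(H)$. For subgroups $H_n$ of $\Gamma$ we have $\bigcap\U(H_n)=\U(\bigcap H_n)$, as one sees from polar and spectral decompositions.
\item[(D3)] The non-commutative spaces $L^s(\Gamma)\subset\U(\Gamma)$ satisfy H\"older's inequality. If $1<s<2$ and $1/s+1/s'=1$, then $\ell^s(\Gamma)\subset L^{s'}(\Gamma)$ by the Hausdorff--Young inequality \cite{Ku}. An element of $L^1(\Gamma)$ is determined by its Fourier coefficients, and these tend to $0$ at infinity. Restricting the coefficients to $H$ defines the conditional expectation $E_H\colon L^1(\Gamma)\to L^1(H)$, which is $\N(H)$-linear.
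\end{itemize}

\subsection*{Kleinian groups}

A \emph{point} of a torsion-free Kleinian group is a maximal abelian subgroup, and a \emph{cusp} is a point isomorphic to $\Z^2$. The group acts on its points by conjugation, written $g\cdot p$. Distinct points intersect trivially, and the stabilizer of $p$ is $p$ itself. We identify a cusp with its parabolic fixed point when convenient.

Let $\Gamma$ be a finitely generated non-abelian torsion-free Kleinian group of infinite covolume.

\begin{itemize}
\item[(K1)] $\Gamma$ is locally indicable \cite{Ho}.
\item[(K2)] If $H_1,H_2$ are finitely generated subgroups, then $H_1$, $H_2$ and all double cosets $H_1gH_2$ are closed in the profinite topology \cite[Theorem~2.2]{MM}.
\item[(K3)] By Scott's core theorem and Thurston's hyperbolization theorem, $\Gamma$ is isomorphic to a geometrically finite group with non-empty domain of discontinuity \cite{Mo}. Such a group has critical exponent less than $2$ \cite{Su}. Its finitely generated subgroups are geometrically finite \cite{Mo}, and so is the intersection of any two of them \cite{Hr}.
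\end{itemize}

\section{Preparation}

Put $G=\pi_1(M)$, and let $f_i\colon F_i\to M$ be essential singular surfaces with slopes $R_1\ne R_2$.

\subsection*{Planes and triples}

The cusps of $G$ correspond to the boundary components of the universal cover $\widetilde M$. A \emph{plane} of $F_i$ is a component of the pull-back of $\widetilde M\to M$ under $f_i$. It is a copy of the universal cover of $F_i$, equipped with a map to $\widetilde M$. Since $f_i$ is essential, distinct boundary lines of a plane lie on distinct cusps.

A \emph{triple} $(p,P_1,P_2)$ consists of a cusp $p$ over $T$ and planes $P_i$ of $F_i$, each having a boundary line on $p$. An element of $G$ fixing a triple is a translation parallel to both $R_1$ and $R_2$, so $G$ acts freely on triples. Boundary components representing $k_1R_1$ and $k_2R_2$ contribute $|k_1k_2|\,\Delta(R_1,R_2)$ orbits. Hence
\begin{equation}\label{Eq:Triples}
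\#\{\text{$G$-orbits of triples}\}=\Delta(R_1,R_2)\,b_1b_2 .
\end{equation}

\subsection*{Metrics on surfaces}

Straightening an ideal triangulation gives the interior of $F_i$ a complete hyperbolic metric of area $-2\pi\chi_i$, for which $f_i$ is $1$-Lipschitz. Let $\ell_i$ be the length of $R_i$ on the maximal horotorus for $T$. The ends of $F_i$ in the maximal cusp neighborhood have total area at least $b_i\ell_i$, so $b_i\ell_i\le-2\pi\chi_i$; see \cite{HRW} and \cite[Section~5]{A1}. If $a$ is the area of this horotorus, it follows that
\begin{equation}\label{Eq:Area}
a\cdot\Delta(R_1,R_2)\le\ell_1\ell_2\le4\pi^2\cdot\frac{-\chi_1}{b_1}\cdot\frac{-\chi_2}{b_2}.
\end{equation}
Every slope on the maximal horotorus has length at least $1$.

In Section~5 we perturb the straightened maps slightly so that they are smooth, $2$-Lipschitz, transverse to each other, and products near the ends.

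\subsection*{Surfaces from exceptional slopes}

The following is standard.

\begin{lemma}\label{Lem:Exceptional}
If $R$ is exceptional and $\pi_1(M(R))$ is infinite, then there is an essential singular surface with slope $R$ and $-\chi/b\le1$. If $M(R)$ has non-empty boundary, the surface can be taken to be embedded.
\end{lemma}

\begin{proof}
By geometrization, either $M(R)$ contains an essential sphere, disk, annulus or torus, or it is a closed irreducible Seifert fibered space. In the first case put $X=M(R)$. In the second, let $X$ be a finite cover which is a circle bundle over an orientable surface of positive genus; it contains an essential torus. Let $M'\subset X$ be the preimage of $M$.

Take an essential sphere in $X$ if there is one, an essential disk if there is a disk but no sphere, and an essential annulus or torus otherwise. Among surfaces of this kind choose one, $\Sigma$, meeting the filling solid tori in the least number $b$ of meridian disks. Since $M'$ is hyperbolic, $b\ge1$.

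By minimality, $F=\Sigma\cap M'$ is incompressible. It is not a disk, and it is not a boundary-parallel annulus, since then $\Sigma$ would bound a ball. As $\partial M'$ consists of tori, $F$ is therefore boundary-incompressible, and $\chi(F)<0$ by hyperbolicity. Its projection to $M$ is an essential singular surface with slope $R$, and $-\chi(F)=b-\chi(\Sigma)\le b$.
\end{proof}

\section{A bound for all manifolds}

In this section we prove Theorem~\ref{Thm:Eight} by comparing ideal triangulations of the two surfaces.

\subsection{Labels of edges}

Assume $R_1\ne R_2$. Isotope $F_1$ and $F_2$ to be transverse, with boundary curves straight on each torus and disjoint wherever their slopes agree. On each torus, orient the curves of $\partial F_i$ in parallel. Choose these orientations so that all points of $\partial F_1\cap\partial F_2$ have the same sign. If $F_1\cap F_2$ contains $n$ arcs, then $\Delta(R_1,R_2)\,b_1b_2\le2n$.

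Two planes $P_1,P_2$ meet in at most one point on any given cusp. So a lift of an arc of $F_1\cap F_2$ joins two distinct cusps, and the arc is essential in both surfaces. Extend the parallelism classes of these arcs in $F_i$ to an ideal triangulation $\tau_i$ of $F_i$. It has $-2\chi_i$ triangles.

A lift of an edge of $\tau_i$ joins two distinct cusps. The $G$-orbit of this unordered pair is the \emph{type} of the edge. The \emph{sign} of the edge is $+$ if a band around it can be oriented so as to induce the chosen orientation of $\partial F_i$ at both ends, and $-$ otherwise. Each triangle has an even number of negative sides: once the triangle is oriented, a side is negative exactly when the chosen orientation agrees with the induced one at one of its ends and not at the other. Since $M$ is orientable, an arc of $F_1\cap F_2$ has opposite signs in $F_1$ and $F_2$. This is the parity rule of \cite{CGLS}.

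The \emph{label} of an edge is the pair (type, sign) in $\tau_1$, and the pair (type, $-$sign) in $\tau_2$. Thus each arc of $F_1\cap F_2$ determines an edge of $\tau_1$ and an edge of $\tau_2$ with the same label.

The next lemma is a form of \cite[Lemma~2.1]{G}.

\begin{lemma}\label{Lem:Parallel}
No two distinct arcs of $F_1\cap F_2$ are parallel in both surfaces.
\end{lemma}

\begin{proof}
Suppose that $e$ and $e'$ are. Lift $e$ to an arc in $P_1\cap P_2$ joining cusps $p$ and $q$. For $i=1,2$, the arc $e'$ has a lift in $P_i$ joining $p$ and $q$. These two lifts differ by an element of $G$ preserving $\{p,q\}$. Its square fixes both cusps, so the element is trivial. Hence $P_1\cap P_2$ contains two arcs ending on $p$, which is impossible.
\end{proof}

\begin{lemma}\label{Lem:Triangle}
No triangle of $\tau_i$ has three sides of the same type.
\end{lemma}

\begin{proof}
Regard $G$ as a subgroup of $PSL_2(\C)$. Choose, for each cusp $p$, a vector $v_p\in\C^2$ spanning the line $p\in\C P^1$, so that $v_{g\cdot p}=\pm gv_p$. This is possible because parabolic elements fixing $p$ preserve $v_p$ up to sign. Then $\det(v_p,v_q)$ depends, up to sign, only on the type of $\{p,q\}$.

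Suppose that a lifted triangle has vertices $p,q,q'$ and sides of a single type. The three determinants agree up to sign, so $v_{q'}=\pm v_p\pm v_q$. Two of the ordered pairs $(p,q)$, $(q,q')$, $(q',p)$ lie in one $G$-orbit. After renaming, some $g\in G$ sends $(p,q)$ to $(q,q')$. In the basis $v_p,v_q$ we see that $g$ has trace $\pm1$. So $g$ has order $3$, a contradiction.
\end{proof}

\subsection{Proof and best possibility of Theorem~\ref{Thm:Eight}}

\begin{proof}[Proof of Theorem~\ref{Thm:Eight}]
For a triangle $t$ and a label $\lambda$, let $m_\lambda(t)$ be the number of sides of $t$ with label $\lambda$. Each edge occurs twice as a side, so Lemma~\ref{Lem:Parallel} gives
\[
n\le\frac14\sum_{t_1\in\tau_1}\sum_{t_2\in\tau_2}\ \sum_\lambda m_\lambda(t_1)\,m_\lambda(t_2).
\]
By Lemma~\ref{Lem:Triangle}, $m_\lambda(t)\le2$. Hence the innermost sum exceeds $4$ only if $t_1$ and $t_2$ both have labels $\lambda,\lambda,\lambda'$ for some $\lambda\neq\lambda'$. This cannot happen, because the number of labels with second entry $-$ is even for $t_1$ and odd for $t_2$. Therefore $n\le(-2\chi_1)(-2\chi_2)$, and \eqref{Eq:Eight} follows.

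The figure-eight knot exterior contains essential twice-punctured tori with slopes $4$ and $-4$. They have $-\chi/b=1$ and $\Delta=8$.
\end{proof}

Corollary~\ref{Cor:Genus} follows from $-\chi_i/b_i=1+(2g_i-2)/b_i$.

\section{A bound for manifolds of large volume}

The proof of Theorem~\ref{Thm:Two} has three parts. We first establish an inequality of Hanna Neumann type in Kleinian groups of infinite covolume (Proposition~\ref{Prop:Crossing}). We then show that most of the triples counted in \eqref{Eq:Triples} are visible within a bounded distance of $T$ (Lemma~\ref{Lem:Good}). Finally we apply the inequality in a geometric limit.

\subsection{An inequality for groups of infinite covolume}

Let $\Gamma$ be a finitely generated non-trivial torsion-free Kleinian group of infinite covolume. If $\Gamma$ is abelian it has only one point, and the statements below are trivial. So we assume (K1)--(K3).

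Let $I$ be the augmentation ideal of $\C\Gamma$, and put
\[
W=\D(\Gamma)\otimes_{\C\Gamma}I,\qquad c(g)=1\otimes(g-1).
\]
Then $W$ is a finite-dimensional left vector space over $\D(\Gamma)$, and $c(gh)=c(g)+g\,c(h)$. So $g*w=gw+c(g)$ is an affine action of $\Gamma$ on $W$. Each $g\ne1$ has the unique fixed vector $(1-g)^{-1}c(g)$. Consequently each point $p$ has a unique fixed vector $z_p$, and $z_{g\cdot p}=g*z_p$.

A \emph{configuration} $(H,A)$ is a finitely generated subgroup $H$ together with a non-empty $H$-invariant set $A$ of points. Let $L(H,A)$ be the $\D(H)$-span of the vectors $z_p-z_q$ with $p,q\in A$, and let $d(H,A)$ be its dimension over $\D(H)$.

A \emph{crossing} of configurations $(H_1,A_1)$ and $(H_2,A_2)$ is a triple $(p,g_1H_1,g_2H_2)$ such that
\begin{itemize}
\item $p$ is a cusp, and $g_1\cdot A_1\cap g_2\cdot A_2$ contains $p$ and at least one other point;
\item $p\cap g_1H_1g_1^{-1}\cap g_2H_2g_2^{-1}$ is trivial.
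\end{itemize}

\begin{proposition}\label{Prop:Crossing}
The number of $\Gamma$-orbits of crossings is at most
\[
2\,d(H_1,A_1)\,d(H_2,A_2).
\]
\end{proposition}

We need three lemmas. The first bounds $d$ from above.

\begin{lemma}\label{Lem:Dimension}
Suppose that $H$ is generated by $k$ elements and that $A$ contains exactly $j$ free $H$-orbits. Then $d(H,A)\le\max(k-1,0)+j$.
\end{lemma}

\begin{proof}
Fix $p_0\in A$, and put $z_0=z_{p_0}$ and $c_0(h)=h*z_0-z_0$. This is a cocycle, so the $\D(H)$-span $L_0$ of its values on generators $h_1,\dots,h_k$ contains $c_0(H)$. We have
\[
z_{h\cdot p}-z_0=h(z_p-z_0)+c_0(h).
\]
In particular, if some $h\ne1$ in $H$ fixes $p$, then $z_p-z_0\in L_0$. So $L(H,A)$ lies in the span of $L_0$ and one vector $z_p-z_0$ from each free orbit.

If the orbit of $p_0$ is free, one of these $j$ vectors can be taken to be zero. Otherwise $c_0(h)=0$ for some $h\ne1$. Write $h-1=\sum u_i(h_i-1)$ with $u_i\in\C H$. Then $\sum u_ic_0(h_i)=0$ is a non-trivial relation, and $\dim L_0\le k-1$.
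\end{proof}

The second lemma is where infinite covolume is essential.

\begin{lemma}\label{Lem:Independent}
\textup{(1)} Let $K$ be the intersection of two finitely generated subgroups of $\Gamma$, and let $p_1,\dots,p_k$ be cusps lying in distinct free $K$-orbits. If
\[
\sum_{i=2}^ku_i(z_{p_i}-z_{p_1})=0,\qquad u_i\in\D(\Gamma)\cap\U(K),
\]
then every $u_i$ is zero.

\textup{(2)} If $p$ is a cusp and $q\ne p$ is a point, then $z_p\ne z_q$.
\end{lemma}

\begin{proof}
Realize $\Gamma$ as in (K3), acting on the unit ball with center $o$. Choose $s\in(1,2)$ larger than the critical exponent. Let $\varphi$ be a function on the closed ball which is Lipschitz for the Euclidean metric. For $x$ in the closed ball, define a function $\zeta_x$ on $\Gamma$ by $\zeta_x(g)=\varphi(g^{-1}x)$. Then $h\zeta_x=\zeta_{hx}$ for the left regular action.

The cocycle $c_\varphi(h)=\zeta_{ho}-\zeta_o$ satisfies
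\[
|c_\varphi(h)(g)|\le C_h\,e^{-\operatorname{dist}(o,go)}.
\]
Hence $c_\varphi(h)\in\ell^s(\Gamma)\subset L^{s'}(\Gamma)$. There is a $\D(\Gamma)$-linear map $\Phi\colon W\to\U(\Gamma)$ with $\Phi\circ c=c_\varphi$.

We claim that for each cusp $p$, the operator $z=\Phi(z_p)$ lies in $L^1(\Gamma)$ and has Fourier coefficients $\zeta_p-\zeta_o$. Let $\alpha,\beta$ generate $p$, and put
\[
\Theta=(1-\alpha)^*(1-\alpha)+(1-\beta)^*(1-\beta).
\]
From $(1-\alpha)z=c_\varphi(\alpha)$ and $(1-\beta)z=c_\varphi(\beta)$ we get
\[
z=\Theta^{-1}(1-\alpha)^*c_\varphi(\alpha)+\Theta^{-1}(1-\beta)^*c_\varphi(\beta).
\]
Under the Fourier transform of $p\cong\Z^2$, the operators $\Theta^{-1}(1-\alpha)^*$ and $\Theta^{-1}(1-\beta)^*$ become functions on the $2$-torus bounded by a multiple of $1/|\xi|$, where $|\xi|$ is the distance to the origin. They lie in $L^s$ because $s<2$. By H\"older's inequality, $z\in L^1(\Gamma)$.

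The coefficient function of $z$ and the function $\zeta_p-\zeta_o$ both solve $(1-\alpha)\psi=c_\varphi(\alpha)$. Both tend to zero along every coset $\langle\alpha\rangle g$, the first by (D3) and the second because $\alpha^no\to p$ as $|n|\to\infty$. Their difference is $\alpha$-invariant and therefore zero. This proves the claim.

For (1), it suffices by symmetry to show that $u_2=0$. The group $K$ is geometrically finite, so each of its limit points is conical or is fixed by a parabolic element of $K$. A parabolic fixed point of $\Gamma$ is not conical, and $p_i$ has trivial stabilizer in $K$. So every $p_i$ lies in the domain of discontinuity of $K$, and $p_2$ is isolated in $K\cdot\{p_1,\dots,p_k\}$. Choose $\varphi$ equal to $1$ at $p_2$ and to $0$ on the rest of this set. By the claim, $E_K\Phi(z_{p_i}-z_{p_1})$ is $1$ for $i=2$ and is $0$ for $i>2$.

Now apply $\Phi$ to the given relation, multiply on the left by an element $v$ as in (D2), and apply $E_K$. We obtain $vu_2=0$, so $u_2=0$.

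For (2), take $g\ne1$ in $q$. If $z_p=z_q$, then $z_{g\cdot p}=g*z_q=z_p$, although $g\cdot p\ne p$. This contradicts (1) with $K$ trivial.
\end{proof}

The third lemma uses supermodularity in the manner of Friedman \cite{F}.

\begin{lemma}\label{Lem:Super}
Let $\Gamma'$ be a normal subgroup of finite index in $\Gamma$, let $Q=\Gamma/\Gamma'$, and let $L_1,L_2$ be $\D(\Gamma')$-subspaces of $W$. With all dimensions taken over $\D(\Gamma')$,
\[
\sum_{g\in Q}\dim(L_1\cap gL_2)\le\dim L_1\cdot\dim L_2 .
\]
\end{lemma}

\begin{proof}
The group $Q$ permutes the $\D(\Gamma')$-subspaces $L$ of $W$. The function
\[
e(L)=\sum_{g\in Q}\dim(L_1\cap gL)-\dim L_1\cdot\dim L
\]
is $Q$-invariant, takes finitely many values, and satisfies
\[
e(L+L')+e(L\cap L')\ge e(L)+e(L').
\]
So a sum of subspaces maximizing $e$ again maximizes $e$. Hence the maximum is attained at a $Q$-invariant subspace $L$. By (D1), $L$ is a $\D(\Gamma)$-subspace, so either $L=0$ or $\dim L\ge|Q|$. In both cases
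\[
e(L)=|Q|\dim(L_1\cap L)-\dim L_1\cdot\dim L\le0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Crossing}]
Write $d_i=d(H_i,A_i)$, and assume that both are finite and consider any finite set of orbits of crossings. (Only finite $d_i$ will occur, and otherwise the same argument applies whenever the bound is not vacuous.) We can represent these orbits as $(p,H_1,g_jH_2)$, where $g_1,\dots,g_J$ lie in distinct double cosets. For a given $j$, let $k_j\ge1$ be the number of cusps $p$ that occur. They lie in distinct free orbits of $K_j=H_1\cap g_jH_2g_j^{-1}$. We must show that $\sum k_j\le2d_1d_2$.

Let $\Gamma_n$ be a descending cofinal sequence of normal subgroups of finite index. Put
\[
H_{i,n}=H_i\Gamma_n,\qquad K_{j,n}=H_{1,n}\cap g_jH_{2,n}g_j^{-1}.
\]
By (K2), $\bigcap_nK_{j,n}=K_j$, and the double cosets $H_{1,n}g_jH_{2,n}$ are distinct for large $n$. Let $L_{i,n}$ be the $\D(H_{i,n})$-span of $L(H_i,A_i)$; its dimension over $\D(H_{i,n})$ is at most $d_i$. The intersection $L_{1,n}\cap g_jL_{2,n}$ is a $\D(K_{j,n})$-space containing $z_p-z_q$ for all $p,q\in A_1\cap g_j\cdot A_2$.

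We claim that, for large $n$, this intersection has dimension at least $k_j/2$ over $\D(K_{j,n})$. It is non-zero by Lemma~\ref{Lem:Independent}(2), which settles the case $k_j=1$. For $k_j\ge2$, consider the $k_j-1$ vectors $z_{p_i}-z_{p_1}$ formed from our cusps. Their rank over $\D(K_{j,n})$ is non-decreasing in $n$, hence eventually constant. From then on, one fixed subfamily is a basis of their span. If some vector were not in this subfamily, its coefficients would be independent of $n$ by uniqueness. They would lie in $\bigcap_n\D(K_{j,n})\subset\U(K_j)$, contrary to Lemma~\ref{Lem:Independent}(1). So the rank is $k_j-1\ge k_j/2$, as claimed.

Fix a large $n$, and write $|H|$ for $[H:\Gamma_n]$. The $j$-th double coset consists of $|H_{1,n}||H_{2,n}|/|K_{j,n}|$ cosets $g\Gamma_n$. For each of them, $L_{1,n}\cap gL_{2,n}$ is a translate of $L_{1,n}\cap g_jL_{2,n}$, and so has dimension at least $|K_{j,n}|\,k_j/2$ over $\D(\Gamma_n)$. Lemma~\ref{Lem:Super} now gives
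\[
|H_{1,n}||H_{2,n}|\sum_j\frac{k_j}{2}\le d_1|H_{1,n}|\cdot d_2|H_{2,n}| .\qedhere
\]
\end{proof}

\subsection{Good triples}

We return to $M$, with the maps $f_i$ normalized as in Section~3. Fix $\mu\in(0,1)$ smaller than the Margulis constant, and let $0<\delta\le\mu$. For a point $p$ of $G$, let $B_p\subset\HH^3$ be the set of positions moved a distance at most $\delta$ by some non-trivial element of $p$. These sets are pairwise disjoint, and $B_p$ is a horoball when $p$ is a cusp.

Give a product of planes $P_1\times P_2$ the maximum metric. A \emph{coincidence} is a pair $(x_1,x_2)\in P_1\times P_2$ whose two entries have the same image in $\HH^3$. Let $\rho$ be a positive integer. A triple $(p,P_1,P_2)$ is \emph{good} if $P_1\times P_2$ contains two coincidences at distance at most $3\rho$, one with image in $\partial B_p$ and one with image in $B_q$ for some point $q\ne p$. Otherwise it is \emph{bad}.

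\begin{lemma}\label{Lem:Good}
The number of $G$-orbits of bad triples is at most $C(\delta)\chi_1\chi_2/\rho$, where $C(\delta)$ depends only on $\delta$.
\end{lemma}

\begin{proof}
Truncate $M$ and the surfaces deep in the cusps. The fiber product of $f_1$ and $f_2$ is then a compact $1$-manifold. For a triple $t=(p,P_1,P_2)$, the two boundary lines on $p$ have algebraic intersection number $\pm1$. Hence some arc of coincidences in $P_1\times P_2$ starts at an intersection of these lines and ends elsewhere. It ends on a cusp other than $p$, because $P_1$ and $P_2$ have no other boundary lines on $p$. Let $w_t$ be the last position on this arc with image in $B_p$. We make these choices $G$-equivariantly.

Suppose that $t$ is bad. The arc eventually enters some $B_q$ with $q\ne p$, but not within distance $3\rho$ of $w_t$. So for $j=1,\dots,\rho$ it contains a position $w_{t,j}$, at distance $j$ from $w_t$, whose image lies in no $B_q$ at all. If $t'\ne t$ is another triple with the same planes, then $w_{t'}$ is more than $3\rho$ from $w_t$, again because $t$ is bad. Therefore the open balls of radius $1/2$ about the $w_{t,j}$, over all bad $t$ and all $j$, are pairwise disjoint in $\bigsqcup P_1\times P_2$.

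These balls lie in the set $\Omega$ of pairs $(x_1,x_2)$ whose two images are within distance $1$ of a common position $y\in\HH^3$ lying in no $B_q$. The group $G$ acts freely on $\Omega$, and $\Omega/G\to F_1\times F_2$ preserves volume locally. The orbit of such a $y$ is $\delta$-separated. So the number of points of any $G$-orbit within distance $3$ of $y$ is bounded by a constant $C_0(\delta)$, and this bounds the fibers of $\Omega/G\to F_1\times F_2$. Thus $\operatorname{vol}(\Omega/G)\le4\pi^2C_0(\delta)\chi_1\chi_2$. Each orbit of bad triples accounts for $\rho$ disjoint balls of a fixed volume, and the lemma follows.
\end{proof}

\subsection{Proof of the inequality \eqref{Eq:Two}}

Suppose that for some $\varepsilon>0$ there are manifolds $M_n$, with $\operatorname{vol}(M_n)\to\infty$, each containing two surfaces that violate \eqref{Eq:Two}.

\subsection*{The limit}

By \eqref{Eq:Area}, the maximal horotorus for $T$ in $M_n$ has area less than $2\pi^2$. Its slopes have length at least $1$, so its diameter is uniformly bounded. Take a base point on the boundary of the component of the $\mu$-thin part corresponding to $T$. After passing to a subsequence, the pointed manifolds $M_n$ converge geometrically to a hyperbolic manifold $M_\infty$. It has infinite volume. Otherwise, for large $n$, $M_n$ would be $M_\infty$ or a Dehn filling of it, and the volumes would be bounded \cite[Chapters~5 and~6]{Th}.

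Choose constants in the following order.
\begin{itemize}
\item $\eta>0$ satisfies $\eta+2(1+2\eta)^2\le2+\varepsilon$.
\item $r\ge1$ satisfies $\cosh(r/2)-1\ge1/\eta$.
\item $\delta<\mu/2$ is so small that an isometry moving $y\in\HH^3$ by at most $2\delta$ moves everything within distance $8r$ of $y$ by less than $\mu$.
\item $\rho$ is a positive integer with $C(\delta)/\rho\le\eta$.
\end{itemize}
Let $T_n\subset M_n$ be the image of $\partial B_p$, for $p$ over $T$. These tori lie within a bounded distance of the base points.

Take compact connected submanifolds $Y\subset Y^+$ of $M_\infty$, and let $\Gamma$ be the image of $\pi_1(Y)$ in $\pi_1(M_\infty)$. It is a finitely generated Kleinian group of infinite covolume, finitely presented by Scott's theorem. For large $n$, we identify $Y^+$ with a submanifold of $M_n$ by an embedding that respects base points and changes lengths of paths by a factor of at most $2$. Choosing first $Y$, then $Y^+$, and then $n$ large enough, we arrange the following.
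\begin{itemize}
\item[(Y1)] In $M_n$, $Y$ contains the $(6\rho+5r)$-neighborhood of $T_n$, and $Y^+$ contains the $2r$-neighborhood of $Y$.
\item[(Y2)] The kernel of $\pi_1(Y)\to\Gamma$ dies in $\pi_1(Y^+)$.
\end{itemize}
Fix such an $n$, and write $M=M_n$ and $G=\pi_1(M)$. We may assume that both $f_i$ are transverse to $\partial Y$. Lengths are measured in $M$ unless stated otherwise.

Let $\widehat Y$ be the cover of $Y$ with deck group $\Gamma$; it lies in the universal cover of $M_\infty$. By (Y2), the inclusion $Y\subset M$ induces a homomorphism $\psi\colon\Gamma\to G$ and a $\psi$-equivariant map $\pi\colon\widehat Y\to\HH^3$ to the universal cover of $M$. The map $\pi$ is a covering of a component of the preimage of $Y$.

\subsection*{Marks}

Call $y\in\widehat Y$ \emph{thin} if $\pi(y)$ lies in some $B_p$ and the $5r$-ball about $\pi(y)$ projects into $Y$. Then a loop of length at most $\delta$ gives an element $\gamma\in\Gamma$ such that $1\ne\psi(\gamma)\in p$ and $\gamma$ moves $y$ by at most $2\delta$ in the metric of $M_\infty$. Let the \emph{mark} $m(y)$ be the point of $\Gamma$ containing $\gamma$. It has three properties.

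\begin{itemize}
\item[(M1)] If thin positions $y,y'$ are joined in $\widehat Y$ by a path of length at most $4r$, then $m(y)=m(y')$. Indeed, the two corresponding elements both move $y'$ by less than $\mu$ in the metric of $M_\infty$, so they commute. In particular, $m$ is well defined and $\Gamma$-equivariant.
\item[(M2)] If $\pi(y)\in B_p$, then $1\ne\psi(m(y))\subset p$, since $\psi(m(y))$ is abelian and contains $\psi(\gamma)$. Thus $m(y)$ determines $p$.
\item[(M3)] If $y$ lies over $T_n$, then $m(y)$ is a cusp on which $\psi$ is injective. Indeed, the short loop is homotopic within $Y$ to a loop on $T_n$. So $m(y)$ contains the image of $\pi_1(T_n)$, which is a copy of $\Z^2$ injected by $\psi$. This subgroup has finite index in the torsion-free group $m(y)$.
\end{itemize}

\subsection*{Configurations}

Let $f\colon F\to M$ be either of the two surfaces, with $\chi=\chi(F)$. Let $S$ be a component of $f^{-1}(Y)$. A \emph{sheet} over $S$ is a component of the pull-back of $\widehat Y\to Y$ to $S$. The map $\pi$ sends each sheet into a plane of $F$, and this assignment is $\psi$-equivariant.

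Choose one sheet over $S$. Let $H_S\le\Gamma$ be its stabilizer, which is the image of $\pi_1(S)$. Let $A_S$ be the set of marks of the thin positions in its image in $\widehat Y$. If $A_S$ is non-empty, then $(H_S,A_S)$ is a configuration, and the sheets over $S$ correspond to the cosets of $H_S$.

\begin{lemma}\label{Lem:Total}
The sum of $d(H_S,A_S)$ over all $S$ with $A_S\neq\emptyset$ is at most $(1+2\eta)(-\chi)$.
\end{lemma}

\begin{proof}
We estimate the two terms of Lemma~\ref{Lem:Dimension} separately.

\emph{Free orbits.} Let $x\in S$ have a lift with thin image $y$. Suppose that $F$ has an essential loop at $x$ of length at most $2r$. This loop lies in $S$, and gives $h\in H_S$, which is non-trivial because $f$ is injective on $\pi_1$. By (M1), $h$ fixes $m(y)$. So free orbits arise only from those $x$ at which the $r$-ball in $F$ is embedded.

Take a maximal $r$-separated set among all such $x$. Balls of radius $r/2$ about its members are embedded and disjoint, and each has area at least $2\pi/\eta$. So the set has at most $\eta(-\chi)$ members. Every such $x$ is joined to a member by a path of length at most $r$, which lies in $f^{-1}(Y)$. By (M1), the two give the same orbit of marks. Hence the sets $A_S$ contain at most $\eta(-\chi)$ free orbits in total.

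\emph{Generators.} Consider the disks in $F$ bounded by components of $f^{-1}(\partial Y)$. Any two are nested or disjoint. Call such a disk \emph{small} if it maps into $Y^+$. A loop in $f^{-1}(Y)$ lying in a small disk is trivial in $\Gamma$, because $Y^+\subset M_\infty$. A disk which is not small contains a position at distance at least $r$ from its boundary, by (Y1). It therefore has area at least $2\pi/\eta$.

If $S$ lies in a small disk, then $H_S$ is trivial. Otherwise, let $S^+$ be the union of $S$ with all the small disks bounded by components of $\partial S$. Then $H_S$ is generated by $1-\chi(S^+)$ elements. The surfaces $S^+$ are pairwise disjoint. Discard those which are disks, since for them $H_S$ is trivial. No disk component of the complement of the remaining $S^+$ is small, so there are at most $\eta(-\chi)$ such components. All other complementary components have non-positive Euler characteristic. Therefore
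\[
\sum\bigl(-\chi(S^+)\bigr)\le(1+\eta)(-\chi),
\]
where the sum is over the remaining $S^+$. Now apply Lemma~\ref{Lem:Dimension}.
\end{proof}

\subsection*{Counting the triples}

Let $(p,P_1,P_2)$ be a good triple. Let $(x_1,x_2)$ and $(x_1',x_2')$ be coincidences as in the definition, with images in $\partial B_p$ and $B_q$ respectively. The geodesic from $x_i$ to $x_i'$ in $P_i$ maps into the ball of radius $6\rho$ about the first image. By (Y1), this ball projects into $Y$. After translating the triple by an element of $G$, we can therefore lift the ball to $\widehat Y$.

The two images lift to thin positions $y$ and $y'$. The two geodesics lift to sheets $\widehat S_1$ and $\widehat S_2$, which $\pi$ sends into $P_1$ and $P_2$. Both sheets pass through $y$ and $y'$. By (M2), $m(y)\ne m(y')$, and by (M3), $m(y)$ is a cusp. If $\gamma\in m(y)$ stabilizes both sheets, then $\psi(\gamma)$ fixes $(p,P_1,P_2)$. Then $\psi(\gamma)=1$, and $\gamma=1$ by (M3).

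So $(m(y),\widehat S_1,\widehat S_2)$ is a crossing of $(H_{S_1},A_{S_1})$ and $(H_{S_2},A_{S_2})$, where $S_i$ is the component of $f_i^{-1}(Y)$ under $\widehat S_i$. By (M2), this crossing determines the triple $\psi$-equivariantly. Thus distinct $G$-orbits of good triples give distinct $\Gamma$-orbits of crossings.

Sum Proposition~\ref{Prop:Crossing} over all pairs $(S_1,S_2)$ and use Lemma~\ref{Lem:Total}. There are at most $2(1+2\eta)^2\chi_1\chi_2$ orbits of good triples. By Lemma~\ref{Lem:Good} and \eqref{Eq:Triples},
\[
\Delta(R_1,R_2)\,b_1b_2\le\bigl(2(1+2\eta)^2+\eta\bigr)\chi_1\chi_2\le(2+\varepsilon)\chi_1\chi_2 .
\]
This contradicts the choice of $M_n$, and proves \eqref{Eq:Two}. \qed

\subsection{Best possibility and corollaries of Theorem~\ref{Thm:Two}}

\subsubsection{Best possibility}

Let $\Pi$ be a hyperbolic pair of pants. Let $K\subset\Pi\times S^1$ be a knot lying in a thin slab $\Pi\times J$, whose projection to $\Pi$ is a figure-eight geodesic. This geodesic fills $\Pi$, so the exterior of $K$ is hyperbolic \cite[Theorem~1.3]{CR}. Let $M_k$ be its $k$-fold cyclic cover in the $S^1$-direction, and let $T$ be the boundary torus of one lift of $K$. Then $\operatorname{vol}(M_k)=k\operatorname{vol}(M_1)$.

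The diagram of $K$ on $\Pi$ has one crossing. Its two checkerboard surfaces lift to $M_k$, and their slopes $R_1,R_2$ on $T$ are at distance $2$. One surface is a disk with two holes and the other is a M\"obius band with one hole, the holes being boundary curves of $\Pi$. After capping off, $M_k(R_1)$ contains an annulus joining essential curves on two distinct boundary tori. Likewise $M_k(R_2)$ contains a M\"obius band bounded by an essential curve on a boundary torus.

Neither filling is hyperbolic, and both have infinite fundamental group. By Lemma~\ref{Lem:Exceptional}, $M_k$ contains embedded essential surfaces with slopes $R_i$ and $-\chi_i/b_i\le1$. They satisfy
\[
\Delta(R_1,R_2)=2\ge2\cdot\frac{-\chi_1}{b_1}\cdot\frac{-\chi_2}{b_2}.
\]
This completes the proof of Theorem~\ref{Thm:Two}.

\subsubsection{Corollaries}

\begin{proof}[Proof of Corollary~\ref{Cor:Filling}]
Put $V=V(1/2)$. Lemma~\ref{Lem:Exceptional} and Theorem~\ref{Thm:Two} give $\Delta\le5/2$, hence $\Delta\le2$. Slopes at distance $1$ or $2$ have distinct images in the projective line over $\Z/3\Z$, which has four elements. The manifolds $M_k$ give the last assertion.
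\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:List}]
Such a manifold has volume at most $V$. By the theorem of J{\o}rgensen and Thurston \cite[Chapter~5]{Th}, all hyperbolic manifolds of volume at most $V$ are obtained from finitely many by filling some, or none, of their cusps.
\end{proof}

\section{Known results and open problems}

The first estimates of the distance for surfaces of higher genus came from intersection graphs. Gordon and Litherland \cite{GL} treated the case where one surface is planar. For orientable surfaces of positive genus, Torisu \cite{T} obtained $\Delta<36(2g_1-1)(2g_2-1)$, and Rieck \cite{R} obtained $\Delta<18(2g_1+1)(g_2+1)$.

Hass, Rubinstein and Wang \cite{HRW} used cusp geometry to prove an inequality of the form \eqref{Eq:Eight}, valid for singular surfaces. With Agol's length estimate \cite{A1}, its constant is $36/a$, where $a$ is the area of the maximal horotorus. The sharp bound $a\ge2\sqrt3$ of \cite{GHMTY} makes this $6\sqrt3\approx10.39$. The constant $8$ was known for punctured tori \cite{G} and for Montesinos knots \cite{IM}. Lemma~\ref{Lem:Triangle} is a counterpart, for types of arcs, of a fact about triples of horoballs used by Cao and Meyerhoff \cite{CM}.

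For large volume, Agol \cite{A2} showed that $a\ge2\pi-o(1)$. This gives the constant $18/\pi+o(1)\approx5.73$, to be compared with $2+o(1)$ in Theorem~\ref{Thm:Two}. The use of a geometric limit of infinite volume follows his paper.

Among results on exceptional slopes, Lackenby and Meyerhoff \cite{LM} proved the bound $\Delta\le8$ for one-cusped manifolds. Gordon and Wu \cite{GW} classified the pairs of toroidal fillings at distance at least $4$. Lee and Teragaito \cite{LT} showed that an annular and a toroidal filling at distance $3$ force $\partial M$ to consist of at most three tori. Corollary~\ref{Cor:List} gives a finiteness statement at distance $3$ for all pairs of exceptional fillings with infinite fundamental group, including small Seifert fibered ones.

Proposition~\ref{Prop:Crossing} is modeled on the strengthened Hanna Neumann inequality of Friedman \cite{F} and Mineyev \cite{Mi}. Passing to subgroups of finite index in this setting is an idea of Jaikin-Zapirain \cite{J}. Antol\'in and Jaikin-Zapirain \cite{AJ} combined it with the Linnell ring and double coset separability to treat surface groups. Producing $\ell^s$-cocycles from Lipschitz functions at infinity, as in Lemma~\ref{Lem:Independent}, is a construction found in Bourdon and Pajot \cite{BP}.

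Our argument needs surfaces that are injective on $\pi_1$, and Lemma~\ref{Lem:Exceptional} does not supply them when the filling is spherical.

\begin{problem}
Does Corollary~\ref{Cor:Filling} hold for fillings with finite fundamental group as well?
\end{problem}

\begin{problem}
Find an explicit value of $V$, and an explicit list as in Corollary~\ref{Cor:List}. Does Theorem~\ref{Thm:Two} hold with $\varepsilon=0$?
\end{problem}

\end{document}
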